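\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathrm{d}}
\def\e{\epsilon}
\def\bt{\mathbf{t}}
\def\cV{\mathcal{V}}
\def\cN{\mathcal{N}}
\def\rO{\mathrm{O}}
\def\supp{\operatorname{supp}}

\begin{document}

\title{Conformally flat manifolds in spheres of linear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garsia proved that every closed Riemann surface embeds conformally in $\R^3$. For conformally flat manifolds of dimension $n\ge3$, Nash's theorem supplies embeddings in dimension about $n^2/2$. We prove that every compact conformally flat $n$-manifold has a smooth conformal embedding in $\R^{6(n+2)}$, and that every compact hyperbolic $n$-manifold has a smooth isometric embedding in $\R^{20(n+2)}$. Linear growth is optimal in both statements.
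\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold $(M^n,g)$ is \emph{conformally flat} if $g$ is locally a multiple of a flat metric, and an immersion $f:M\to S^N$ is \emph{conformal} if it induces a multiple of $g$. Locally one may take $N=n$. Globally the holonomy of $M$ intervenes, and we ask how large $N$ must be. Throughout, maps are $C^\infty$ and manifolds are connected.

Work on conformally flat submanifolds has concentrated on low codimension, where they are scarce. Cartan \cite{Ca} described the hypersurfaces for $n\ge4$, and Pinkall \cite{Pi} showed that the compact ones are classical Schottky manifolds. Moore \cite{Mo} found topological obstructions in codimension at most $n-3$. Donaldson and Terng \cite{DT} treated codimension $n-2$ with flat normal bundle: they lifted the immersion to the light-cone and identified its structure equations with a soliton system. That codimension is still too small for the basic compact examples. Indeed, let $(M,g)$ be compact and flat or hyperbolic, and let $f$ induce $e^{2u}g$. At a minimum of $u$ the induced sectional curvatures are non-positive, so Otsuki's lemma \cite{Ot} gives
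\begin{equation}\label{eq:lower}
N\ge 2n-1.
\end{equation}

Much less is known about existence. Garsia \cite{Ga} settled the case $n=2$. In higher dimensions the general results come from Nash's theorem \cite{Na}, in the sharpened forms of Gromov \cite{Gr} and G\"unther \cite{Gu}. These need more than $n(n+1)/2$ dimensions, and a generic metric has no isometric immersion in fewer than $n(n+1)/2$ \cite{GR}. Hyperbolic space embeds in $\R^{6n-5}$ and immerses in $\R^{4n-3}$ isometrically, by work of Blanu\v sa \cite{Bl} and Henke \cite{He}, but their formulae do not descend to compact quotients. We know of no sub-quadratic bound in the literature for compact conformally flat manifolds, or for compact hyperbolic manifolds.

We show that the growth in \eqref{eq:lower} is the true one:
\begin{enumerate}
\item Every compact conformally flat $n$-manifold, $n\ge3$, embeds conformally in $\R^{6(n+2)}\subset S^{6(n+2)}$ (theorem \ref{thm:conf}).
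\item Every compact hyperbolic $n$-manifold embeds isometrically in $\R^{20(n+2)}$ (theorem \ref{thm:hyp}).
\end{enumerate}
Nothing is assumed about the fundamental group, the holonomy or the developing map.

In these dimensions the equations are heavily overdetermined for large $n$, so approximate solutions cannot be corrected as in Nash's proof. Every step below is instead exact. We work in the light-cone model, where $M$ lies locally in Minkowski space, and use two constructions. The first applies the identity
\[|\D(b+A)|^2=|\D(b-A)|^2+4(\D A,\D b)\]
to the position vector $b$ and the gradient $A$ of a smoothed piecewise linear convex function. We arrange that $(\D A,\D b)$ is a sum of $n+2$ squares of differentials of global functions. If $A$ is close to $b$, this trades the multivalued position vector for a uniformly small section of a flat bundle. The second construction immerses a neighbourhood of the zero section of a flat bundle isometrically. It uses a cover by $n+2$ layers of disjoint sets, and each layer costs only a bounded number of dimensions.

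Several ingredients have older sources. The passage to $b\pm A$ is Minty's parameterisation of a monotone graph \cite{Mi}, and in the piecewise linear limit it is a folding map, in the spirit of Zalgaller \cite{Za}. The basic step of the second construction is a smooth relative of Brehm's extension step \cite{Br}. Like the Ribaucour transforms of \cite{DT}, it changes frames by a reflection in a moving vector. Dajczer and Florit \cite{DF} obtained conformally flat submanifolds by cutting flat Lorentzian ones, as we do in section \ref{sec:conf}.

Section \ref{sec:cone} sets up the light-cone picture and produces the sums of squares. Flat bundles are treated in section \ref{sec:flat}. The conformal embeddings are built in section \ref{sec:conf} and the isometric ones in section \ref{sec:hyp}.

\section{Light-cones, thickenings and sums of squares}\label{sec:cone}

We write $(\ ,\ )$ for a Euclidean or Lorentzian form, and $|v|^2=(v,v)$ whatever its sign. Thus $|\D F|^2$ is the quadratic form induced by a map $F$. Products of $1$-forms are symmetric.

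\subsection*{Lorentzian thickenings}

\begin{defn}
A \emph{thickening} of dimension $r$ is a manifold $W$ with an atlas in $\R^{r-1,1}$ whose transition maps are locally in $\rO^+(r-1,1)$, the group of linear isometries preserving time orientation.
\end{defn}

The tangent bundle of $W$ is flat. We identify a point $b$ with its position vector, so that $b+A$ is a point of $W$ whenever $A$ is a small vector at $b$. Smallness and distance refer to a fixed auxiliary Riemannian metric.

A hyperbolic $n$-manifold has charts in the hyperboloid $|x|^2=-1$. The points $\mu x$ with $\mu>0$ form a thickening of dimension $n+1$.

Now let $(M^n,g)$ be conformally flat, with $n\ge3$. Locally there is an isometric immersion $F_0$ of $M$ into the future light-cone of $\R^{n+1,1}$, and by Liouville's theorem it is unique up to $\rO^+(n+1,1)$ (see \cite{HJ}). Let $\hat F_0$ be the null normal with $(F_0,\hat F_0)=-1$. The maps
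\[(x,\mu,\nu)\mapsto\mu F_0(x)+\nu\hat F_0(x)\]
make a neighbourhood $W$ of $C=\{\nu=0\}$ in $M\times(0,\infty)\times\R$ into a thickening of dimension $n+2$. The form induced on $C$ is $\mu^2g$. We call $C$ the \emph{cone} and the curves $x=\text{const}$ its \emph{generators}.

We shall twice invert a map which is controlled only in $C^0$.

\begin{rem}\label{rem:degree}
Let $\Psi_0$ be a diffeomorphism between open sets and $K$ a compact subset of its image. Suppose that $\Psi$ is a local diffeomorphism on a fixed neighbourhood of $\Psi_0^{-1}(K)$, and is uniformly close enough to $\Psi_0$. Then $\Psi$ has a smooth inverse near $K$, uniformly close to $\Psi_0^{-1}$. Indeed, on a small ball about $\Psi_0^{-1}(x)$ the map $\Psi$ has degree $\pm1$ at $x$ and a Jacobian of constant sign, so $x$ has exactly one preimage there.
\end{rem}

\subsection*{Sums of squares}

\begin{lemm}\label{lemm:part}
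Let $\Omega$ be a relatively compact open subset of a manifold. Let finitely many open sets $U_i$ cover $\overline\Omega$, let $\ell_i$ be smooth near $\overline{U_i}$, and put $\phi(b)=\max\{\ell_i(b): b\in U_i\}$. Suppose that $\ell_i<\phi$ on $\overline\Omega\cap\partial U_i$, and that at most $m$ of the $\ell_i$ attain the maximum at any point of $\overline\Omega$. Then for each $\eta>0$ there are smooth functions $p_i\ge0$ and $t_1,\ldots,t_m\ge0$ on $\Omega$, and a smooth map $\bt:\Omega\to\R^{2m}$, such that:
\begin{enumerate}
\item $\sum p_i=1$ and $\supp p_i\subset\{b\in U_i:\ell_i(b)\ge\phi(b)-\eta\}$,
\item $\sum p_i\,\D\ell_i$ is exact and $\sum\D p_i\,\D\ell_i=\sum\D t_j^2=|\D\bt|^2$,
\item $\sum t_j>0$, and each $t_j$ is a finite sum of smooth non-negative functions with disjoint supports, each support lying in some $U_i$,
\item the value $\bt(b)$ determines all the $p_i(b)$.
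\end{enumerate}
\end{lemm}

\begin{proof}
The boundary hypothesis makes $\phi$ continuous on $\overline\Omega$. Let $J(b)$ be the set of $i$ with $b\in\overline{U_i}$ and $\ell_i(b)\ge\phi(b)-\eta$. By compactness we may decrease $\eta$ so that $|J(b)|\le m$ always, and $b\in U_i$ for all $i\in J(b)$. Put $\kappa=\eta/m^2$. For each set of indices $I$ with $1\le|I|\le m$, define
\[\ell_I=\frac1{|I|}\sum_{i\in I}\ell_i+\kappa|I|\qquad\text{on }U_I=\bigcap_{i\in I}U_i,\]
and let $\psi=\max_I\ell_I\ge\phi+\kappa$. If $b\in\overline{U_I}$ and $\ell_I(b)\ge\phi(b)$, then $\sum_{i\in I}(\phi-\ell_i)\le\eta$ at $b$, so $I\subset J(b)$. In particular $\ell_I<\phi$ near $\partial U_I$.

Choose a smooth $\theta:\R\to\R$ which vanishes on $(-\infty,0]$ and has $\theta'>0$ on $(0,\infty)$. Scale it so that $\chi(s)=\int_0^s(\theta')^2$ satisfies $\chi(\kappa/2m)=1$. The equation
\[\sum_I\chi(\ell_I-\lambda)=1\]
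has a unique solution $\lambda$, and $\lambda\ge\psi-\kappa/2m>\phi$. Each term therefore vanishes near $\partial U_I$, and $\lambda$ is smooth by the implicit function theorem. Set
\[p_I=\chi(\ell_I-\lambda),\qquad t_I=\theta(\ell_I-\lambda),\qquad p_i=\sum_{I\ni i}\frac{p_I}{|I|},\]
extending by zero. Then (1) holds. Since $\sum p_I=1$, the form $\sum p_i\D\ell_i=\D\lambda+\sum\chi(\ell_I-\lambda)\D(\ell_I-\lambda)$ is exact, and
\[\sum\D p_i\,\D\ell_i=\sum\D p_I\,\D(\ell_I-\lambda)=\sum\D t_I^2.\]

Suppose that $I\ne I'$ both have $j$ elements and that $b\in\supp t_I\cap\supp t_{I'}$. Then $\ell_I,\ell_{I'}\ge\lambda$ at $b$. Hence $I\cup I'\subset J(b)$, and this union has $j+k\le m$ elements for some $k\ge1$. At $b$ we have
\[j(\ell_I+\ell_{I'})=(j+k)\ell_{I\cup I'}+(j-k)\ell_{I\cap I'}-2\kappa k^2\le2j\psi-2\kappa,\]
where the middle term is absent if $k=j$. One of $\ell_I,\ell_{I'}$ is thus at most $\psi-\kappa/m<\lambda$, a contradiction. So $t_j=\sum_{|I|=j}t_I$ satisfies (2) and (3). Finally choose distinct unit vectors $\mathbf u_I\in\R^2$, and let $\bt$ have the components $\sum_{|I|=j}t_I\mathbf u_I$. Its value determines every $t_I$, and hence every $p_I$.
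\end{proof}

\begin{rems}\label{rem:gen}
We apply the lemma in a thickening of dimension $r$, to affine functions $\ell_i$ with gradients $a_i$. The vector field $A=\sum p_ia_i$ is then a gradient, and
\begin{equation}\label{eq:squares}
(\D A,\D b)=\sum_j\D t_j^2=|\D\bt|^2.
\end{equation}
The bound on ties is arranged by Sard's theorem. Adding small generic constants to the $\ell_i$ allows $m=r+1$. If the $\ell_i$ are linear and $\phi$ has no zeros, then multiplying them by generic constants near $1$ allows $m=r$, because their ratios are constant in the radial direction.
\end{rems}

\section{Straightening a flat bundle}\label{sec:flat}

\subsection*{Gates}

Fix an integer $r$ and a number $s>0$, and put $s_k=(k+1)s$ for $0\le k\le r$.

\begin{defn}
A \emph{gate} is a smooth map $(P,Q)$ from a neighbourhood of the line $z=0$ in the $(z,t)$-plane to $\R^a\times\R^{a'}$ such that
\[|\D P|^2+|\D Q|^2=\D z^2+\D t^2,\qquad P(0,t)=0,\]
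and such that $P=((-1)^kz,0,\ldots,0)$ and $Q=Q(0,t)$ for $t$ near $s_k$.
\end{defn}

\begin{lemm}\label{lemm:gate}
\begin{enumerate}
\item There is a gate with $a=a'=2$.
\item For a sequence $\rho\to0$ there are gates with $a=4$ and $a'=3$, all defined for $|z|\le s/\pi^2$, with $|P|^2+|Q|^2=z^2+\rho^2$. They converge uniformly, together with their $z$-derivatives, to $P=(-ze^{i\pi t/s},0)\in\C\times\R^2$ and $Q=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Take a unit-speed plane curve $c$ with $c'=((-1)^k,0)$ near $s_k$, and use d'Alembert's formula
\[P=\tfrac12\big(c(t+z)-c(t-z)\big),\qquad Q=\tfrac12\big(c(t+z)+c(t-z)\big).\]

(2) There is a positively homogeneous isometric immersion $\Phi:\R^2\setminus0\to\R^3$ with $|\Phi(x)|=|x|$, and with $\Phi(x_1,x_2)=(|x_1|,x_2,0)$ for $|x_2|\le|x_1|$. It is the cone over a closed unit-speed curve in $S^2$, obtained by joining the two prescribed arcs with loops of length $\pi/2$.

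For a large integer $L$ put $\rho=s/L\pi$ and $\alpha=\pi/2L$. Let $p=\rho(\cos\frac t\rho,\sin\frac t\rho)$ and $\zeta=z\sin\alpha$, so that $|\zeta|\le\rho/2$. Define
\[\hat P=\tfrac12\big(\Phi(p+(\zeta,0))-\Phi(p-(\zeta,0))\big),\qquad Q=\tfrac12\big(\Phi(p+(\zeta,0))+\Phi(p-(\zeta,0))\big).\]
The parallelogram law gives $|\D\hat P|^2+|\D Q|^2=\D\zeta^2+\D t^2$ and $|\hat P|^2+|Q|^2=\zeta^2+\rho^2$. For $t$ near $l\pi\rho$, where $l$ is an integer, we have $\hat P=((-1)^l\zeta,0,0)$ and $Q=\Phi(p)$. On $l\pi\rho\le t\le(l+1)\pi\rho$ set
\[P=\Big(-e^{(2l+1)i\alpha}\big(z\cos\alpha-(-1)^li\hat P_1\big),\ \hat P_2,\ \hat P_3\Big).\]
Near $t=l\pi\rho$ the formulae on both sides give $P=(-ze^{2li\alpha},0,0)$, so $P$ is smooth. Taking $l=(k+1)L$ gives the condition at $s_k$. The two identities follow from those for $\hat P$. The convergence follows because the $z$-derivatives of $\hat P$ and $Q$ are bounded by $\sin\alpha$.
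\end{proof}

\subsection*{The straightening theorem}

Let $\cV\to\Omega$ be a flat bundle with fibre $\R^{r-1,1}$ and structure group $\rO^+(r-1,1)$. We write its points as $(b,y)$, with $y$ taken in a flat trivialisation. The form $|\D y|^2$ is then globally defined on $\cV$.

\begin{thm}\label{thm:flat}
Let $t_1,\ldots,t_m$ satisfy (3) of lemma \ref{lemm:part}, where $\cV$ has a parallel frame over each $U_i$. Let $K\subset\Omega$ be compact.
\begin{enumerate}
\item There is a map $G$ from a neighbourhood of the zero section over $K$ to $\R^{r+3m,1}$ with
\begin{equation}\label{eq:G}
|\D G|^2=|\D y|^2+\sum_j\D t_j^2.
\end{equation}
Its time co-ordinate vanishes on the zero section, and $\partial_yG(b,0)$ preserves time orientation.
\item There is a neighbourhood $\cN$ of the zero section over $K$ and, for arbitrarily small $\rho>0$, a map $G:\cN\to\R^{r+6m,1}$ satisfying \eqref{eq:G} and $|G|^2=|y|^2+m\rho^2$.
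\end{enumerate}
\end{thm}

\begin{proof}
Choose $s$ so that $\max_jt_j>(r+2)s$ on $K$, and fix a gate. Write $P=(P_1,P')$. Let $K_j$ be the set of points of $K$ at which $t_i\ge(r+2)s$ for some $i\le j$. Thus $K_0=\emptyset$ and $K_m=K$. Let $\mathbb B_j=\R^{r+j(a-1),1}$, so that $\mathbb B_j=\mathbb B_{j-1}\times\R^{a-1}$.

We construct by induction maps $G_j$ into $\mathbb B_j\times(\R^{a'})^j$, defined near the zero section over $K_j$, such that:
\begin{enumerate}
\item[(a)] $|\D G_j|^2=|\D y|^2+\sum_{i\le j}\D t_i^2$,
\item[(b)] $G_j(b,0)=(0,Q(0,t_1),\ldots,Q(0,t_j))$,
\item[(c)] the linear isometry $\partial_yG_j(b,0)$ preserves time orientation,
\item[(d)] locally, $G_j$ is a smooth function of $(t_1,\ldots,t_j,y)$.
\end{enumerate}
Suppose that $G_{j-1}$ is given. Where $t_j\le s_0$ we put $G_j=(G_{j-1},0,Q(0,t_j))$. The summands of $t_j$ have disjoint supports, so the rest of the construction can be done on one such support at a time. There we choose a parallel orthonormal frame $v_1,\ldots,v_r$, with $v_1$ future time-like.

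We shall find orthonormal vectors $e_1,\ldots,e_r\in\mathbb B_{j-1}$, with $e_1$ future time-like, and maps $H_0=G_{j-1},H_1,\ldots,H_r$. Each $H_k$ will satisfy (a)--(d) for the index $j-1$, together with
\begin{equation}\label{eq:straight}
H_k(b,y+hv_i)=H_k(b,y)+he_i\qquad(i\le k)
\end{equation}
for small $y$ and $h$. The map $G_j$ will pass from $H_{k-1}$ to $H_k$ as $t_j$ runs from $s_{k-1}$ to $s_k$.

\emph{The choice of $e_k$.} Write $H=H_{k-1}$, $v=v_k$ and $T=\partial_yH(b,0)$. By (d), the values of $Tv$ form a set of Hausdorff dimension at most $j-1$. Since $\dim\mathbb B_{j-1}\ge r+j$, the candidates for $e_k$ form a manifold of dimension at least $j$. We can thus choose $e=e_k$ different from every value of $Tv$. Then
\[q:=(v,v)-(e,Tv)=\tfrac12|Tv-e|^2>0.\]
Indeed, for $k=1$ the vectors $Tv$ and $e$ are distinct points of one sheet of a hyperboloid. For $k>1$ both lie in the positive definite space $e_1^\perp$, because $Tv_1=e_1$.

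\emph{The step from $H_{k-1}$ to $H_k$.} For $s_{k-1}\le t\le s_k$ put
\[\sigma=\frac{z-(-1)^{k-1}P_1}{\sqrt2},\qquad\omega=\frac{z+(-1)^{k-1}P_1}{\sqrt2}.\]
Since $|\partial_zP_1|\le1$, the derivatives $\sigma_z$ and $\omega_z$ are non-negative, and their sum is $\sqrt2$. Write $\tilde y=y-\sigma v$ and consider the following equation for $z$:
\begin{equation}\label{eq:implicit}
(v,\tilde y)-(e,H(b,\tilde y))=\omega.
\end{equation}
By (b), $z=0$ is a solution when $y=0$. There the $z$-derivative of the difference of the two sides is $-q\sigma_z-\omega_z<0$. So \eqref{eq:implicit} defines a smooth function $z(b,y,t)$ for small $y$. Set
\[\tilde H(b,y,t)=\big(H(b,\tilde y)+\sigma e,\ P',\ Q\big).\]
Using $(e,e)=(v,v)$ and \eqref{eq:implicit}, we find
\begin{align*}
|\D(H+\sigma e)|^2-|\D y|^2&=|\D H|^2-|\D\tilde y|^2+2\,\D\sigma\,\big((e,\D H)-(v,\D\tilde y)\big)\\
&=\sum_{i<j}\D t_i^2-2\,\D\sigma\,\D\omega.
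\end{align*}
On the other hand $2\,\D\sigma\,\D\omega=\D z^2-\D P_1^2=|\D P'|^2+|\D Q|^2-\D t^2$. Hence
\begin{equation}\label{eq:tildeH}
|\D\tilde H|^2=|\D y|^2+\sum_{i<j}\D t_i^2+\D t^2.
\end{equation}

For $t$ near $s_{k-1}$ we have $\sigma=0$, so $\tilde H=(H_{k-1},0,Q(0,t))$. For $t$ near $s_k$ we have $\omega=0$ and $\sigma=\sqrt2z$. There $\tilde H=(H_k,0,Q(0,t))$ for a map $H_k$ independent of $t$.

Equation \eqref{eq:implicit} is unchanged by $y\mapsto y+hv_i$ for $i<k$. At $t=s_k$ it is also unchanged by $(y,\sigma)\mapsto(y+hv,\sigma+h)$. This proves \eqref{eq:straight} for $H_k$. For both $\tilde H$ and $H_k$, property (a) follows from \eqref{eq:tildeH}, (b) from $z(b,0,t)=0$, and (c) from continuity in $t$. Property (d) is clear. We put $G_j=\tilde H(b,y,t_j(b))$ where $s_{k-1}\le t_j\le s_k$.

\emph{Extension.} After $r$ steps, (b) and \eqref{eq:straight} give
\[H_r\Big(b,\sum y_iv_i\Big)=\Big(\sum y_ie_i,\ Q(0,t_1),\ldots,Q(0,t_{j-1})\Big).\]
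The right side makes sense on the whole support, whether or not $b$ lies near $K_{j-1}$. We use it to define $G_j=(H_r,0,Q(0,t_j))$ wherever $t_j\ge s_r$. Now $G_j$ is defined near $K_j$, and the induction is complete. The gate of lemma \ref{lemm:gate}(1) gives (1).

For (2) we use the gates of lemma \ref{lemm:gate}(2). The calculation leading to \eqref{eq:tildeH}, with the differentials removed, gives $|G_j|^2=|y|^2+j\rho^2$. It remains to show that the domains do not shrink as $\rho\to0$.

We add one hypothesis to the induction, for each $G_j$ and $H_k$. On a fixed neighbourhood of the zero section, the map and its $y$-derivative converge uniformly to $T^\infty(b)y$ and $T^\infty(b)$, where $T^\infty$ is locally a Lipschitz function of the same $t_i$ as in (d). The dimension count then lets us choose $e_k$, independently of $\rho$, outside the set of values of $T^\infty v_k$. By compactness $q$ is bounded below by a positive constant.

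Equation \eqref{eq:implicit} now converges uniformly, with its derivatives in $y$ and $z$, to a linear equation in $(y,z)$ whose $z$-coefficient is bounded away from zero. For small $\rho$ it therefore has a unique solution $z$ in a fixed interval, for all $y$ in a fixed neighbourhood of zero. This solution converges, with its $y$-derivative, to that of the linear equation. So $\tilde H$ and $H_k$ satisfy the added hypothesis.
\end{proof}

\begin{rems}\label{rem:kernel}
If $\D G(\xi)=0$, then $\D y(\xi)=0$. This follows by pairing $\xi$ with vertical vectors in \eqref{eq:G}.

Along the zero section, the step from $H_{k-1}$ to $H_k$ composes $T$ with the reflection in the hyperplane $(Tv-e)^\perp$. The point of the construction is that all $r$ steps of a layer use the same extra co-ordinates.
\end{rems}

\section{Conformal embeddings}\label{sec:conf}

\begin{thm}\label{thm:conf}
Every compact conformally flat manifold of dimension $n\ge3$ has a conformal embedding in $\R^{6(n+2)}$ and a conformal immersion in $\R^{5(n+2)}$.
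\end{thm}

\begin{proof}
Let $C\subset W$ be the cone and thickening of section \ref{sec:cone}, and put $r=m=n+2$. We immerse part of $C$ isometrically in a Minkowski space and then cut it with a hyperplane.

\emph{Step 1: moving inside the cone.} Cover $M$ by finitely many small round balls, each lying inside a slightly larger one. Let $U_i$ be the part of $W$ over the $i$th larger ball. On $C$ the smaller ball is given by $\ell_i>0$, where $\ell_i=(a_i,\cdot\,)$ is linear, and $\ell_i<0$ on $C\cap\partial U_i$. The function $\phi=\max\ell_i$ is positive and homogeneous on $C$. By remarks \ref{rem:gen}, lemma \ref{lemm:part} applies near $C\cap\{\frac13\le\phi\le3\}$. Taking $\eta=\frac1{10}$, we obtain $A$ and $t_j$ satisfying \eqref{eq:squares} and $\phi-\frac1{10}\le(A,b)\le\phi$.

Fix $\e>0$ so small that $X=b+\e A$ and $Z=b-\e A$ are $C^1$-small perturbations of the identity. Then
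\begin{equation}\label{eq:coarse}
|\D X|^2=|\D Z|^2+4\e\sum\D t_j^2,\qquad|X|^2=|Z|^2+4\e(A,b).
\end{equation}
Let $X$ run along a generator from $\phi=\frac12$ to $\phi=2$. By \eqref{eq:coarse}, $Z$ is future time-like and its velocity is non-zero and future causal. Hence
\[u=\sqrt{-|Z|^2/4\e}=\sqrt{(A,b)}\]
has positive derivative along the generator, and it passes through $1$. So $S=\{u=1\}$ is a smooth section of $C$, and $u$ is a co-ordinate on the generators near $S$.

We regard the functions $2\sqrt\e\,t_j$ as functions of $Z$; they still satisfy (3) of lemma \ref{lemm:part}. Apply theorem \ref{thm:flat}(1) to them and to $TW$, over a small compact neighbourhood of $Z(S)$. This gives a map $G(Z,y)$, with time co-ordinate $\tau(Z,y)$.

Let $E$ be the hyperbolic manifold $\{|Z|^2=-4\e\}\subset W$, and let $\pi$ be radial projection onto $E$. The function $h\mapsto\tau(Z,h\pi(Z))$ vanishes at $0$ and has positive derivative there. Choose $h_0,c_0>0$ so that, near $Z(S)$,
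\begin{equation}\label{eq:sign}
h\,\tau(Z,h\pi(Z))\ge c_0h^2\qquad\text{for }|h|\le h_0.
\end{equation}
We take $h_0$ so small that all of this applies on $C_0=\{|u-1|\le h_0\}\subset C$.

\emph{Step 2: folding.} Let $\delta>0$ be small. Choose a finite $\delta$-dense set of points $a_i'$ in a fixed compact neighbourhood of $\pi(Z(C_0))$ in $E$. Put $\ell_i'(B)=(a_i',B)$ on the set where $\pi(B)$ is within hyperbolic distance $3\delta$ of $a_i'$. On each ray these functions are negative and decrease with that distance, so the maximum is attained by the nearest points. After a generic rescaling, lemma \ref{lemm:part} applies. It gives a field $A'=\sum p_i'a_i'$ and a map $\bt'$ with
\[A'(B)=\pi(B)+O(\delta),\qquad(\D A',\D B)=|\D\bt'|^2.\]

If $\eta$ is small enough, the image of $\D A'$ is everywhere space-like. Indeed, by compactness, the $\ell_i'$ with $B\in\supp p_i'$ then all attain the maximum at one point near $B$. The differences of the corresponding $a_i'$ are orthogonal to that time-like vector, and they span a space containing the image of $\D A'$.

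It follows that $B\mapsto\frac12(B+A')$ is a local diffeomorphism. For if $\D A'(\xi)=-\xi$, then $\xi$ lies in a space-like subspace, while $|\xi|^2=-|\D\bt'(\xi)|^2\le0$. This map is $O(\delta)$-close to the diffeomorphism $B\mapsto\frac12(B+\pi(B))$. By remark \ref{rem:degree} we can solve $Z=\frac12(B+A')$ smoothly for $B$ near $Z(C_0)$. Put $Y=\frac12(B-A')=Z-A'$. Then
\begin{equation}\label{eq:fine}
|\D Z|^2=|\D Y|^2+|\D\bt'|^2,\qquad Y=(u-1)\pi(Z)+O(\delta).
\end{equation}
For small $\delta$ we may therefore define
\[F=\big(G(Z,Y),\bt'\big):C_0\to\R^{r+3m,1}\times\R^{2m}=\R^{6(n+2),1}.\]
By \eqref{eq:G}, \eqref{eq:coarse} and \eqref{eq:fine}, we have $|\D F|^2=|\D X|^2=\mu^2g$.

\emph{Step 3: cutting.} Along a generator $F$ is a null curve. Its velocity is never zero. Otherwise $\D Y$ would vanish on the generator, by remarks \ref{rem:kernel}, and the non-zero causal velocity of $Z$ would lie in the image of $\D A'$. Hence the time co-ordinate $\tau$ of $F$ has non-zero derivative along the generators.

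By \eqref{eq:sign} and \eqref{eq:fine}, $\tau$ has opposite signs at $u=1\pm h_0$ when $\delta$ is small. So $\{\tau=0\}$ is a smooth section $\mu=\mu(x)$ of the cone, on which $u=1+O(\delta)$. The restriction of $F$ to this section is a map $f:M\to\R^{6(n+2)}$ with $|\D f|^2=\mu(x)^2g$. Using the $m$ scalar functions $t_j'$ in place of $\bt'$ gives a conformal immersion in $\R^{5(n+2)}$.

\emph{Step 4: injectivity.} Suppose that two points, corresponding to $Z$ and $\tilde Z$, have the same image under $f$. They have the same $\bt'$, hence the same $p_i'$. So $Z$ and $\tilde Z$ are $O(\delta)$ apart, and in a common chart $A'$ takes the same value $a$ at both. Thus $G(Z,Z-a)=G(\tilde Z,\tilde Z-a)$. By remarks \ref{rem:kernel}, the maps $Z\mapsto G(Z,Z-a)$ are immersions. They lie in a compact family independent of $\delta$, so they are injective on balls of a fixed radius. For small $\delta$ we conclude that $Z=\tilde Z$, and the two points coincide.
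\end{proof}

\section{Hyperbolic manifolds}\label{sec:hyp}

In the previous section we spent the conformal factor on removing the time co-ordinate. For an isometric embedding that freedom is not available. Instead we keep the image on a hyperboloid throughout.

\begin{thm}\label{thm:hyp}
Every compact hyperbolic manifold of dimension $n\ge2$ has an isometric embedding in $\R^{20(n+2)}$.
\end{thm}

\begin{proof}
Let $g$ have curvature $-1$ and let $W=\{b=\mu x\}$ be the thickening of $M$. Put $r=n+1$, $m=n+2$ and $K=\{\frac12\le\mu\le2\}$.

\emph{Step 1: two convex functions.} Suppose that $\psi$ has positive definite Hessian near $K$. Let $\ell_i$ be its first order Taylor polynomials at a finite $\delta$-dense set, each taken on the ball of radius $C\delta$ about its base point. Now $\psi-\ell_i$ is comparable to the squared distance from that point. So for large $C$ and small $\delta$, remarks \ref{rem:gen} show that lemma \ref{lemm:part} applies near $K$. It yields a gradient field $\nabla\psi+O(\delta)$ satisfying \eqref{eq:squares}.

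The function $\phi_0=-\log\mu$ has gradient $x/\mu$ and Hessian $g+\D\mu^2/\mu^2$. Apply the construction once to $\phi_0$, and multiply the resulting field by a small positive constant. We obtain $A_0=\nabla\phi_1$ with $(\D A_0,\D b)=\sum\D t_j^2$, such that $\phi_0-\phi_1$ has positive definite Hessian and $\mathrm{Id}-\D A_0$ is invertible near $K$.

Apply theorem \ref{thm:flat}(2) to $TW$ and the functions $\frac12t_j$. Fix $0<\e\le\frac14$ so that the vectors $\e x$ over $K$ lie in the interior of $\cN$. Then fix $\rho$ with $m\rho^2<\frac12\e^2$, and the corresponding map $G$.

Now apply the construction to $\phi_0-\phi_1$, with a new $\delta$ as small as we please. This gives $A'$, $t_j'$ and $\bt'$. The field $A=A_0+A'$ satisfies
\[A=\frac x\mu+O(\delta),\qquad(\D A,\D b)=\sum\D t_j^2+|\D\bt'|^2.\]

\emph{Step 2: a Cayley transform.} For $\beta>0$ define vectors in $\R^{n,1}\times\R$ by
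\[X=\beta\big(b+A,\ 1-(A,b)\big),\qquad Y=\beta\big(b-A,\ 1+(A,b)\big).\]
The vectors $\mathbf p=(b,1)$ and $\mathbf q=(A,-(A,b))$ are orthogonal, and $(\D\mathbf p,\D\mathbf q)=(\D A,\D b)$. Since $X,Y=\beta(\mathbf p\pm\mathbf q)$, it follows that
\begin{equation}\label{eq:cayley}
|X|^2=|Y|^2,\qquad|\D X|^2=|\D Y|^2+4\beta^2(\D A,\D b).
\end{equation}
The map $(b,\beta)\mapsto X\in W\times\R$ is a local diffeomorphism wherever $X$ is time-like. For suppose that $\D X(\xi)=0$. By \eqref{eq:cayley}, $\D Y(\xi)$ is orthogonal to the time-like vector $Y$ and has $|\D Y(\xi)|^2\le0$, so it vanishes. Since $X+Y=2\beta(b,1)$, we get $\xi=0$.

If $A$ were exactly $x/\mu$, we would have
\[X=\beta\big((\mu+\mu^{-1})x,\,2\big),\qquad Y=\beta\big((\mu-\mu^{-1})x,\,0\big).\]
This $X$ is a diffeomorphism on $\{\mu>1\}$. With $h=\sqrt{1-\e^2}$, it takes the time-like value $(x,h)$ at $\beta=h/2$ and $\mu=(1+\e)/h$, where $Y=(\e x,0)$.

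By remark \ref{rem:degree}, for small $\delta$ we can solve $X=(x,h)$ for the true field $A$, with $b$ and $\beta$ smooth functions of $x\in M$. Write $Y=(y,w)$. Then $y-\e x$ and $w$ tend to zero uniformly with $\delta$. Moreover $2\beta=h+w$, and \eqref{eq:cayley} gives $|y|^2=-\e^2-w^2$ and
\[g=|\D y|^2+\D w^2+(h+w)^2\Big(\sum\D t_j^2+|\D\bt'|^2\Big).\]
Define $u=u(w)>0$ by $(h+w)^2=\frac14+u^2$. With $G=G(b,y)$ this becomes
\begin{equation}\label{eq:split}
g=|\D G|^2+\tfrac14|\D\bt'|^2+\D w^2+u^2\sum\big(\D t_j^2+\D t_j'^{\,2}\big).
\end{equation}

\emph{Step 3: passing to Euclidean space.} Put $w_1=\sqrt{w^2+\e^2/2}$. Then
\[|G|^2+w_1^2=m\rho^2-\tfrac12\e^2<0.\]
So $(G,w_1)$ maps $M$ into a hyperbolic space $\mathbb H$ of dimension $d=r+6m+1=7(n+2)$. Its image lies in a compact set independent of $\delta$.

A neighbourhood of that set has an isometric immersion $\Sigma$ in $\R^{2d-1}$, by Schur's formula \cite{Sc}. Explicitly, after scaling the metric of $\mathbb H$ to $\D s^2+e^{2s}\sum_{i<d}\D\xi_i^2$, take the complex co-ordinates $k^{-1}e^{s+ik\xi_i}$ for large $k$, and a primitive of $(1-(d-1)k^{-2}e^{2s})^{1/2}$.

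For the last term of \eqref{eq:split} we use Nash's twist \cite{Na}. The map $\Theta$ to $\C^{2m}$ with components $k^{-1}ue^{ikt_j}$ and $k^{-1}ue^{ikt_j'}$ satisfies
\[|\D\Theta|^2=u^2\sum\big(\D t_j^2+\D t_j'^{\,2}\big)+2mk^{-2}\D u^2.\]
Since $|\D w_1/\D w|<1$, for large $k$ there is a smooth function $v(w)$ with $v'>0$ and
\[\D v^2=\D w^2-\D w_1^2-2mk^{-2}\D u^2.\]
By \eqref{eq:split}, the map
\[f=\big(\Sigma(G,w_1),\ \tfrac12\bt',\ \Theta,\ v\big)\]
is isometric. Its target has dimension $(2d-1)+2m+4m+1=20(n+2)$.

\emph{Step 4: injectivity.} Two points with the same image have the same $w$, $\beta$ and $\bt'$. Their points $b$ and $\tilde b$ are therefore $O(\delta)$ apart, with the same value $a$ of $A'$. Their values of $(G,w_1)$ are then $O(\delta)$ apart too, and so are equal, because $\Sigma$ is a fixed immersion. By remarks \ref{rem:kernel} and the invertibility of $\mathrm{Id}-\D A_0$, the maps
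\[b\mapsto G\big(b,\ \beta(b-A_0(b)-a)\big)\]
are immersions. They lie in a compact family independent of $\delta$. For small $\delta$ it follows that $b=\tilde b$, so the two points have the same $X$ and coincide.
\end{proof}

\begin{rems}
Both proofs apply equally to a compact domain in a non-compact manifold, by working over a slightly larger domain. In particular, a compact flat $n$-manifold $(M,g)$ is a hypersurface of the hyperbolic manifold $(\R\times M,\D s^2+e^{2s}g)$, and so embeds isometrically in $\R^{20(n+3)}$.

We make no claim that the constants are optimal. By \eqref{eq:lower} and theorem \ref{thm:conf}, the least $N$ for which every compact conformally flat $n$-manifold immerses conformally in $S^N$ lies between $2n-1$ and $5n+10$.
\end{rems}

\end{document}
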